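\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\hau}{\mathcal{H}}
\newcommand{\trib}{\mathcal{F}}
\newcommand{\act}{\mathcal{A}}
\newcommand{\hh}{\widetilde h}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrm}[1]{[\![#1]\!]}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\len}{len}
\renewcommand{\theenumi}{\alph{enumi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}[prp]{Lemma}
\theoremstyle{definition}
\newtheorem*{df}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Singularities of randomly forced Burgers turbulence]{The spectrum of singularities of\\ randomly forced Burgers turbulence}
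\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry out the multifractal analysis of the inviscid Burgers equation on the $d$-dimensional torus, driven by a Gaussian potential that is white in time and stationary in space. The spatial spectrum of the potential is arbitrary, with regularity index $\alpha\in(1/2,2)$. Put $\hh=(2\alpha-1)/3$. At any given positive time and for any initial datum, the points where the velocity has H\"older exponent $h$ almost surely form a set of Hausdorff dimension $d-1+h/\hh$, for all $h\in[0,\hh]$. For a large class of forces, which contains the power laws, we prove that no other exponent occurs and that no singularity is oscillating. In one dimension, a force with spectrum $1/|k|$ thus produces the spectrum of singularities $3h$ on $[0,1/3]$. We also show that the singularity sets have large intersection.
\end{abstract}

\maketitle

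\section{Introduction}\label{intro}

Multifractal analysis began with a proposal of U.~Frisch and G.~Parisi \cite{FP}: a turbulent velocity field should have singularities of many orders, each order being carried by a set with its own dimension. This picture has since been established for many explicit random functions, among them L\'evy processes and fields \cite{J,DJ} and wavelet series with independent coefficients \cite{AJ}. The wavelet coefficients of natural signals are not independent, since a large coefficient tends to be followed by large ones at finer scales. M.~Crouse, R.~Nowak and R.~Baraniuk \cite{CNB} modelled this with a Markov chain on the dyadic tree, and A.~Durand \cite{D} determined the singularities of wavelet series built on such a chain. They are governed by the rates at which large coefficients appear and propagate.

In these models the correlations are prescribed. In a flow they are produced by a nonlinear equation, out of a force whose Fourier modes may be independent, and one would like to know which singularities result. We address this question for the inviscid Burgers equation
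\begin{equation}\label{burgers}
\partial_t u+(u\cdot\nabla)u=\partial_t\nabla F,\qquad u(\cdot,0)=\nabla S_0,
\end{equation}
on the torus $\T^d=\R^d/\Z^d$, where $F$ is Brownian in time and rough in space. The force keeps creating shocks at all scales, and each shock carries large wavelet coefficients down to every finer scale. Both mechanisms of \cite{D} are thus present, but they come from the dynamics.

Equation \eqref{burgers} with a power-law force was put forward as a model of turbulence by A.~Chekhlov and V.~Yakhot \cite{CY}. For $d=1$ and a force with spectrum $1/|k|$, they observed Kolmogorov's scaling together with strong intermittency. Other power laws were simulated in \cite{HJ}. Later computations by D.~Mitra, J.~Bec, R.~Pandit and U.~Frisch \cite{MBPF} showed an apparent multiscaling, which these authors attributed to logarithmic corrections; see also \cite[Section~7]{BK}. These studies concern moments of increments. The proposal of Frisch and Parisi is about the pointwise regularity of individual realizations, which is measured as follows.

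\begin{df}[H\"older exponent]
Let $f$ be a locally bounded function on $\R^d$, with scalar or vector values. Its H\"older exponent $h_f(x)$ at $x$ is the supremum of the $h>0$ for which some polynomial $P$ satisfies $f(x')-P(x'-x)={\rm O}(|x'-x|^h)$ as $x'\to x$. If there is no such $h$, then $h_f(x)=0$.
\end{df}

We fix a time $t>0$, write $u$ for $u(\cdot,t)$, and study the sets
\[
E_h=\{x \:|\: h_u(x)=h\}\qquad\text{and}\qquad \widetilde E_h=\{x \:|\: h_u(x)\leq h\}.
\]
The \emph{spectrum of singularities} of $u$ is the map $d_u:h\mapsto\dim E_h$, where $\dim$ is Hausdorff dimension. Our main result is that, with probability one,
\[
d_u(h)=d-1+h/\hh\qquad\text{for all }h\in[0,\hh],
\]
where $\hh$ depends only on the regularity index of $F$. This holds in every dimension and for every initial datum. The force need not be self-similar or isotropic, and it may be as lacunary as one likes. Under a mild condition on the force, we also prove that no point has an exponent larger than $\hh$. The spectrum is then completely known and, unlike that of \cite{D}, it is deterministic. Two further results describe the singularities: they are not oscillating, and the sets $\widetilde E_h$ have large intersection in the sense of K.~Falconer \cite{F}.

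The closest rigorous work is of two kinds. For spatially smooth forces, the variational theory is due to W.~E, K.~Khanin, A.~Mazel and Ya.~Sinai \cite{EKMS} and to R.~Iturriaga and K.~Khanin \cite{IK}. Sharp estimates on moments of increments are surveyed in \cite{Bo}, and H\"older bounds for stochastically forced Hamilton--Jacobi equations are proven in \cite{CS}. Without a force, Ya.~Sinai \cite{S} and G.~Molchan \cite{M} found the dimension of the set of Lagrangian regular points for Brownian and fractional Brownian data in one dimension. For Brownian data, J.~Bertoin \cite{Be} showed that the solution is described by a L\'evy process, whose spectrum is given by \cite{J}. We know of no published determination of the spectrum for a rough force, even for a power law with $d=1$.

As in \cite{J,D}, our lower bound comes from a random covering followed by a transference theorem. The difficulty is to obtain the covering, because the law of the shocks is unknown. We observe the flow from frames carried by the large scales of the force, which is a quantitative use of Galilean invariance. In such a frame we show that a shock of the natural size forms with probability bounded below, \emph{whatever the past of the flow}. The upper bound comes from a one-sided estimate of Oleinik type. We control minimizing paths by comparing them with their chords. This device is classical, and it is used scale by scale for another random variational problem in \cite{OPW}.

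Section \ref{presentation} defines the solution and Section \ref{results} states the results. Section \ref{prep} contains the lemmas common to all the proofs, which are given in Sections \ref{proof1} to \ref{proof3}.

\section{Presentation of the process}\label{presentation}

Functions and subsets of $\T^d$ are identified with periodic ones on $\R^d$. Let $\sigma_k\geq0$, for $k\in\Z^d\setminus\{0\}$, and let $B_k,B'_k$ be independent standard Brownian motions. The potential of the force is
\[
F(x,s)=\sum_{k\neq0}\sigma_k\bigl(B_k(s)\cos(2\pi k\cdot x)+B'_k(s)\sin(2\pi k\cdot x)\bigr).
\]
This is the general form of a centered Gaussian field on the torus that is Brownian in time, stationary in space and has zero spatial mean. Throughout, we assume that its \emph{regularity index}
\[
\alpha=\sup\Bigl\{a\geq0 \:\Big|\: \sum\nolimits_k\sigma_k^2|k|^{2a}<\infty\Bigr\}
\qquad\text{satisfies}\qquad \frac12<\alpha<2.
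\]
The initial potential $S_0$ is any continuous periodic function. It may be random, provided that it is independent of the Brownian motions. We write $\trib_s$ for the completed $\sigma$-field generated by $S_0$ and by the Brownian motions up to time $s$.

Since $F$ need not be differentiable in space, we integrate it along paths in the sense of Young, as in \cite{CG}. Fix reals $\iota>0$, $a$, $\beta$, $\theta$ with
\[
\tfrac12<a<\min(1,\alpha-\iota),\qquad \max(1,\alpha+\iota)<\theta<2,\qquad 1-a<\beta<\tfrac12,
\]
and let $\mu=a+\beta-1>0$. The letters $c$ and $C$ denote positive deterministic constants, which may change from line to line. Let $G$ be continuous on the product of $\R^d$ with a compact time interval. For a subinterval $J=[s,s']$, put $G(y,J)=G(y,s')-G(y,s)$, and let
\[
\nrm{G}=\sup_{J,\,y\neq y'}\frac{|G(y,J)-G(y',J)|}{|J|^\beta\,|y-y'|^a\,(1+|y|+|y'|)^{\theta-a}}.
\]
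Suppose that $\nrm G<\infty$ and that $\xi$ is a continuous path with finite length $\len_J\xi$ on $J$. The Riemann sums $\sum_iG(\xi(s_i),[s_i,s_{i+1}])$ then converge to an integral that is additive in $J$ and satisfies, for every $y\in\xi(J)$,
\begin{equation}\label{young}
\Bigl|\int_JG(\xi,\dd s)-G(y,J)\Bigr|\leq C\nrm G\,|J|^\beta(\len_J\xi)^a\bigl(1+\sup\nolimits_J|\xi|\bigr)^{\theta-a}.
\end{equation}
This follows from Young's argument, in which the points of a partition are removed one at a time, because $J\mapsto(|J|^\beta(\len_J\xi)^a)^{1/(1+\mu)}$ is superadditive. By summing \eqref{young} over a partition, we see that the Riemann sums converge uniformly over bounded families of paths of bounded length. The integral is therefore continuous along uniformly convergent sequences of such paths.

Kolmogorov's criterion, used as in Lemma \ref{frames} below, gives $\nrm F<\infty$ on $[0,t]$ almost surely. As $F$ is periodic with zero mean, the last factor in \eqref{young} can be dropped for $F$, and
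\begin{equation}\label{coercive}
\Bigl|\int_0^tF(\gamma,\dd s)\Bigr|\leq C\nrm F\,(1+\len_{[0,t]}\gamma).
\end{equation}
For a path $\gamma$ in the Sobolev space $H^1(J,\R^d)$, define the action
\[
\act_J(\gamma)=\frac12\int_J|\dot\gamma|^2\,\dd s+\int_JF(\gamma,\dd s),
\]
and let
\begin{equation}\label{lax}
S(x,t)=\min\bigl\{S_0(\gamma(0))+\act_{[0,t]}(\gamma) \:\big|\: \gamma(t)=x\bigr\}.
\end{equation}
By \eqref{coercive} and the continuity of the integral, the minimum is attained, and $S(\cdot,t)$ is continuous and periodic. A path that attains it is called a \emph{minimizer} ending at $x$. By additivity, \eqref{lax} remains true if $S_0$ and $[0,t]$ are replaced by $S(\cdot,t_0)$ and $[t_0,t]$, for any $t_0<t$.

For the partial sums $F_N$ of $F$, formula \eqref{lax} is the Lax--Oleinik representation of the entropy solution of \eqref{burgers}, see \cite{EKMS,IK}. Since $\nrm{F-F_N}\to0$ in probability, \eqref{coercive} shows that the corresponding potentials converge to $S(\cdot,t)$, uniformly in space and in probability.

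The velocity field that we study is $u=\nabla S(\cdot,t)$. We shall see that $S(\cdot,t)$ is Lipschitz. Where it is not differentiable, we let $u(x)$ be the terminal velocity of any minimizer ending at $x$. The exponent $h_u$ does not depend on this choice, by Lemma \ref{osclem}. From now on, $S(x)$ stands for $S(x,t)$.

\section{Statement of the results}\label{results}

\subsection{Preliminary remarks}

The critical exponent is
\[
\hh=\frac{2\alpha-1}{3}.
\]
It has a simple interpretation. At scale $r$, the force creates velocity differences of order $r^{\alpha-1}\tau^{1/2}$ in time $\tau$. These lead to a collision when they reach $r/\tau$, which happens for $\tau=r^{1-\hh}$ and $r/\tau=r^{\hh}$. Our assumption on $\alpha$ says exactly that $0<\hh<1$.

It follows from the definition of $\alpha$ that $\limsup_{|k|\to\infty}\log\sigma_k/\log|k|\geq-\alpha-d/2$. We call the force \emph{diffuse} when equality holds, that is, when
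\begin{equation}\label{diffuse}
\sigma_k\leq|k|^{-\alpha-d/2+{\rm o}(1)}\qquad\text{as }|k|\to\infty.
\end{equation}
Power laws are diffuse. So is any force whose coefficients are uniformly comparable within each shell $2^{j-1}<|k|\leq2^j$, however irregularly they vary with $j$.

\subsection{The spectrum of singularities}

We write $\hau^s$ for $s$-dimensional Hausdorff measure and agree that $\dim\emptyset=-\infty$. The first theorem requires nothing of the force beyond $1/2<\alpha<2$.

\begin{thm}\label{main}
Let $t>0$. With probability one, the set $E_{\hh}$ has full Lebesgue measure and, for all $h\in[0,\hh)$ and all nonempty open sets $O$,
\[
\dim(E_h\cap O)=\dim(\widetilde E_h\cap O)=d-1+h/\hh
\qquad\text{and}\qquad
\hau^{d-1+h/\hh}(E_h\cap O)=\infty.
\]
\end{thm}

\begin{thm}\label{everywhere}
Let $t>0$ and suppose that the force is diffuse. With probability one, $h_u(x)\leq\hh$ at every point $x$. Therefore, with probability one, for all $h\in[0,\infty]$,
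\[
d_u(h)=\begin{cases}d-1+h/\hh&\text{if }h\leq\hh\\[1mm]-\infty&\text{otherwise.}\end{cases}
\]
\end{thm}

\begin{rem}
The force of \cite{CY,MBPF} corresponds to $d=1$ and $\sigma_k=|k|^{-3/2}$, so that $\alpha=1$. The H\"older exponent is then Kolmogorov's value $1/3$ almost everywhere and is nowhere larger, and $d_u(h)=3h$ on $[0,1/3]$. More generally, a force on the circle with spectrum $|k|^{-b}$, where $0<b<3$, gives $\hh=b/3$. Since $S_0$ is arbitrary, the theorems apply in particular to statistically stationary regimes.
\end{rem}

\begin{rem}
For $p>0$, the Legendre transform $\inf_h(ph+d-d_u(h))$ of the spectrum in Theorem \ref{everywhere} is $\min(p\hh,1)$. This is the bifractal law discussed in \cite{CY,MBPF}. A scaling law for averages does not by itself determine a spectrum of singularities, as the examples in \cite{D} show.
\end{rem}

\begin{rem}
Two questions are left open. For a force that is not diffuse, such as a lacunary series, we prove only that the points with $h_u(x)>\hh$ form a null set. Also, the time is fixed in our statements, so we do not exclude a null set of exceptional times.
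\end{rem}

\subsection{Oscillating singularities}

Integration raises the exponent of a cusp $|x|^h$ by one, and that of a chirp $|x|^h\sin|x|^{-b}$ by $1+b$. An excess gain is the mark of an oscillating singularity, see \cite{ABJM}. Such singularities occur almost everywhere for some of the series in \cite{AJ,D}. Here the gain is exactly one.

\begin{prp}\label{cusp}
With probability one, $h_S(x)=1+h_u(x)$ at every point where $h_u(x)<\hh$. If the force is diffuse, this equality holds at every point.
\end{prp}

\subsection{Large intersection properties of the singularity sets}

For $0<s\leq d$, Falconer's class $\mathcal G^s(\R^d)$ consists of the $G_\delta$-sets $E$ such that the intersection of any countable family of similar copies of $E$ has dimension at least $s$. It is closed under countable intersections. A $G_\delta$-set $E$ belongs to it if and only if, for every $s'\in(0,s)$ and every dyadic cube $Q$,
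\begin{equation}\label{net}
\sum\nolimits_i\ell(Q_i)^{s'}\geq\ell(Q)^{s'}\quad\text{whenever the dyadic cubes $Q_i$ cover $E\cap Q$,}
\end{equation}
where $\ell$ denotes side length; see \cite{F,Bu}.

\begin{prp}\label{large}
With probability one, for all $h\in(0,\hh)$, the set $\widetilde E_h$ belongs to the class $\mathcal G^{d-1+h/\hh}(\R^d)$.
\end{prp}

\section{Preparatory lemmas}\label{prep}

The first lemma is deterministic.

\begin{lem}\label{reg}
Let $K=\nrm G<\infty$. Suppose that $\xi$ minimizes $\frac12\int_J|\dot\xi|^2+\int_JG(\xi,\dd s)$ among the paths with the same endpoints.
\begin{enumerate}
\item\label{reg1} The path $\xi$ is of class $C^1$. With $m=\sup_J|\dot\xi|$ and $M=\sup_J|\xi|$, we have
\[
|\dot\xi(s)-\dot\xi(s')|^2\leq CK(1+M)^{\theta-a}m^a|s-s'|^\mu\qquad(s,s'\in J).
\]
\item\label{reg2} Suppose also that $K\leq1$ and $J\subseteq[0,1]$. Let $v$ be a value of $\dot\xi$ or its mean on $J$. If $|v|\leq b$ and $\inf_J|\xi|\leq b$, then
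\[
m\leq2|v|+C_bK^{1/(2-a)}\qquad\text{and}\qquad\sup\nolimits_J|\dot\xi-v|\leq C_bK^{1/2},
\]
where $C_b$ depends only on $b$ and on the fixed exponents.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L=K(1+M)^{\theta-a}$. For an interval $I\subseteq J$, let $p_I$ and $m_I$ be the means of $\dot\xi$ and $|\dot\xi|$ on $I$. Replacing $\xi$ by its chord on $I$ lowers the kinetic term by $\frac12\int_I|\dot\xi-p_I|^2$. Apply \eqref{young} to both paths, with $y$ their common starting point. By minimality,
\begin{equation}\label{chord}
\frac1{|I|}\int_I|\dot\xi-p_I|^2\leq CL|I|^\mu m_I^a.
\end{equation}
If $I'$ is a half of $I$, then $m_{I'}\leq m_I+2|I|^{-1}\int_I|\dot\xi-p_I|$, so that
\[
1+m_{I'}\leq(1+m_I)\bigl(1+C(L|I|^\mu)^{1/2}\bigr).
\]
The product of these factors over successive halvings converges, hence $\dot\xi$ is essentially bounded. We may now replace $m_I$ by $m$ in \eqref{chord}, and (\ref{reg1}) follows from Campanato's characterization of H\"older functions.

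In case (\ref{reg2}), we have $M\leq b+m$, so (\ref{reg1}) gives $m\leq b+C(1+b+m)^{\theta/2}$. As $\theta<2$, both $m$ and $M$ are at most $C_b$. Then (\ref{reg1}) gives $\sup_J|\dot\xi-v|\leq C_b(Km^a)^{1/2}$, which implies both claims.
\end{proof}

By comparison with constant paths, the minimizers of \eqref{lax} that end in $[0,1]^d$ are bounded in $H^1$. By Lemma \ref{reg}(\ref{reg1}) and periodicity, there is thus an almost surely finite bound $v_{\max}$ on the speed of all minimizers, and their velocities are equicontinuous. Let
\[
U(x)=\{\dot\gamma(t) \:|\: \gamma\text{ is a minimizer ending at }x\}.
\]
The map $U$ has a closed graph, by the Arzel\`a--Ascoli theorem. A point where $U(x)$ has more than one element is a \emph{shock}, and $\diam U(x)$ is its strength.

As the coefficients $\sigma_k$ are arbitrary, we need scales at which one shell of frequencies dominates the others. These are analogues of the P\'olya peaks of function theory. For $j\geq0$, let
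\[
\mathcal K_j=\{k \:|\: 2^{j-1}<|k|\leq2^j\},\qquad
\varsigma_j^2=\sum_{k\in\mathcal K_j}\sigma_k^2,\qquad
\overline\varsigma_j=\sup_{i\geq0}\varsigma_i\,2^{\alpha(i-j)-\iota|i-j|}.
\]

\begin{lem}\label{peaks}
We have $\overline\varsigma_j\leq2^{-\alpha j+{\rm o}(j)}$. Moreover, there are an infinite set of integers $\mathcal J$ and a vector $\omega$ with $1/2\leq|\omega|\leq1$ such that, as $j\to\infty$ in $\mathcal J$,
\[
\overline\varsigma_j=\varsigma_j=2^{-\alpha j+{\rm o}(j)}
\qquad\text{and}\qquad
\liminf\ \varsigma_j^{-2}\!\!\sum_{k\in\mathcal K_j,\ |2^{-j}k-\omega|<\epsilon}\!\!\sigma_k^2>0\quad\text{for all }\epsilon>0.
\]
\end{lem}

\begin{proof}
Let $b_i=2^{\alpha i}\varsigma_i$. The definition of $\alpha$ means that $\limsup_i(\log b_i)/i=0$, which gives the first claim. Let $n$ run through a sequence along which $(\log b_n)/n\to0$, and let $j=j(n)$ maximize $i\mapsto b_i2^{-\iota|i-n|}$. By the triangle inequality, $b_i2^{-\iota|i-j|}\leq b_j$ for all $i$, so $\overline\varsigma_j=\varsigma_j$. Also $b_j\geq b_n2^{\iota|j-n|}$, which forces $|j-n|={\rm o}(n)$ and $b_j=2^{{\rm o}(j)}$. Finally, pass to a subsequence along which the probability measures $\varsigma_j^{-2}\sum_{k\in\mathcal K_j}\sigma_k^2\delta_{2^{-j}k}$ converge weakly, and take $\omega$ in the support of the limit.
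\end{proof}

We now define the moving frames. Let $r=2^{-j}$, let $0<\tau<t$ and put $t_0=t-\tau$. Let $(y_0,v_0)$ be an $\trib_{t_0}$-measurable point of $\R^d\times\R^d$. Denote by $F^\flat$ the part of $F$ with frequencies $|k|\leq1/r$. The \emph{frame} started at $(y_0,v_0)$ is the solution on $[t_0,t]$ of the It\^o equation
\[
\dd X=V\,\dd s,\qquad\dd V=\nabla F^\flat(X,\dd s),\qquad(X,V)(t_0)=(y_0,v_0).
\]
A path $\gamma$ is represented in this frame by the path $\xi$ on $[0,1]$ such that
\[
\gamma(t_0+\tau s)=X(t_0+\tau s)+r\xi(s),\qquad\text{whence}\qquad\dot\gamma=V+(r/\tau)\dot\xi.
\]
The force and the potentials at times $t_0$ and $t$ are represented by
\begin{align*}
G(y,s)&=\frac\tau{r^2}\Bigl(\int_{t_0}^{t_0+\tau s}\bigl(F(X+ry,\dd s')-F(X,\dd s')\bigr)-ry\cdot(V(t_0+\tau s)-v_0)\Bigr),\\
f(y)&=\frac\tau{r^2}\bigl(S(y_0+ry,t_0)-S(y_0,t_0)-rv_0\cdot y\bigr),\\
g(y)&=\frac\tau{r^2}\bigl(S(X(t)+ry)-S(y_0,t_0)-\act_{[t_0,t]}(X)-rV(t)\cdot y\bigr).
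\end{align*}

\begin{lem}\label{frames}
\begin{enumerate}
\item\label{frames1} There are independent standard Brownian motions $W_k,W'_k$, independent of $\trib_{t_0}$, such that
\[
G(y,s)=\frac{\tau^{3/2}}{r^2}\sum_k\sigma_k\bigl(W_k(s)\operatorname{Re}\chi_k(y)+W'_k(s)\operatorname{Im}\chi_k(y)\bigr),
\]
where $\chi_k(y)=\exp(2\pi{\rm i}rk\cdot y)-1-2\pi{\rm i}rk\cdot y\,\mathbf 1_{\{r|k|\leq1\}}$.
\item\label{frames2} Let $\kappa=\overline\varsigma_j\tau^{3/2}/r^2$. Then $\esp[\nrm G^q]\leq C_q\kappa^q$ for every $q\geq1$.
\item\label{frames3} With probability one, for all $y$,
\begin{equation}\label{framemin}
g(y)=\min_{\xi(1)=y}\Bigl(f(\xi(0))+\frac12\int_0^1|\dot\xi|^2+\int_0^1G(\xi,\dd s)\Bigr).
\end{equation}
The minimum is attained exactly by the paths that represent minimizers ending at $X(t)+ry$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{frames1}) The path $X$ is adapted, so Young integrals along $X+ry$ are also It\^o integrals. Expanding $\cos(2\pi k\cdot(X+ry))$ and $\sin(2\pi k\cdot(X+ry))$ amounts to rotating $(\dd B_k,\dd B'_k)$ by the adapted angle $2\pi k\cdot X$. By L\'evy's characterization, the rotated processes are independent Brownian motions, independent of $\trib_{t_0}$. It remains to rescale time.

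(\ref{frames2}) Take $a<a'<\min(1,\alpha-\iota)$ and $\max(1,\alpha+\iota)<\theta'<\theta$. Let $M=1+|y|+|y'|$ and $k\in\mathcal K_{j+n}$. If $n>0$, then $|\chi_k(y)-\chi_k(y')|\leq C(2^n|y-y'|)^{a'}$. If $n\leq0$, then on the segment $[y,y']$,
\[
|\nabla\chi_k|\leq C2^n\min(1,2^nM)\leq C2^{n\theta'}M^{\theta'-1},
\]
so $|\chi_k(y)-\chi_k(y')|\leq C2^{n\theta'}|y-y'|^{a'}M^{\theta'-a'}$. Since $\varsigma_{j+n}\leq\overline\varsigma_j2^{-\alpha n+\iota|n|}$, summing over $n$ yields
\[
\esp\bigl[|G(y,1)-G(y',1)|^2\bigr]\leq C\kappa^2|y-y'|^{2a'}M^{2(\theta'-a')}.
\]
By Kolmogorov's criterion for Gaussian fields, the $a$-H\"older constant of $G(\cdot,1)$ on the ball $B(0,2^l)$ has $L^q$-norm at most $C_q\kappa2^{l(\theta'-a)}$. We divide by $2^{l(\theta-a)}$ and sum over $l\geq0$. The weighted H\"older seminorm of $G(\cdot,1)$ then has $L^q$-norm at most $C_q\kappa$. As $G(\cdot,J)$ has the law of $|J|^{1/2}G(\cdot,1)$ and $\beta<1/2$, a second application of the criterion, in time, gives the claim.

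(\ref{frames3}) Consider a Riemann sum for $\int G(\xi,\dd s)$, and write $J_i$ for its intervals in the original time. Since $X$ is Lipschitz, \eqref{young} lets us replace each integral of $F$ along $X+r\xi(s_i)$ by $F(\gamma(\min J_i),J_i)$, with an error ${\rm O}(|J_i|^{1+\mu})$. In the limit,
\[
\int_{t_0}^tF(\gamma,\dd s)=\int_{t_0}^tF(X,\dd s)+\frac{r^2}\tau\int_0^1G(\xi,\dd s)+r\int\xi\cdot\dd V.
\]
The cross term in the kinetic energy is $r\int V\cdot\dd\xi$, and it combines with the last integral into a boundary term. Hence
\[
\act_{[t_0,t]}(\gamma)=\act_{[t_0,t]}(X)+rV(t)\cdot\xi(1)-rv_0\cdot\xi(0)+\frac{r^2}\tau\Bigl(\frac12\int_0^1|\dot\xi|^2+\int_0^1G(\xi,\dd s)\Bigr).
\]
We insert this into \eqref{lax}, started at time $t_0$.
\end{proof}

Note that $G(0,\cdot)=0$. For any function with this property, \eqref{young} gives
\begin{equation}\label{noise}
\Bigl|\int_0^1G(\xi,\dd s)\Bigr|\leq C_1\nrm G\bigl(1+|\xi(1)|^2+\|\dot\xi\|_2^2\bigr),
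\end{equation}
for a constant $C_1$ that we now fix.

The next lemma shows that polynomially many frames suffice to follow all the minimizers. Given $\delta\in(0,1)$, we use the parameters
\begin{equation}\label{param}
r=2^{-j},\qquad\tau=r^{1-\hh+2\delta/3},\qquad\lambda=r^\delta,
\qquad\text{so that}\qquad\tau^{3/2}/r^2=\lambda r^{-\alpha}.
\end{equation}
Let $\mathcal N_j$ be the family of frames for which $y_0$ and $v_0$ belong to $r^2\Z^d\cap B(0,1/r)$. It has at most $Cr^{-6d}$ elements.

\begin{lem}\label{follow}
With probability one, the following holds for all $j$ large enough. In every frame of $\mathcal N_j$, we have $\nrm G\leq\lambda^{15/16}$. Every minimizer ending in $[0,1]^d$ is represented, in some frame of $\mathcal N_j$, by a path with $\sup(|\xi|+|\dot\xi|)\leq C\lambda^{5/8}$.
\end{lem}

\begin{proof}
By Lemma \ref{peaks}, $\kappa\leq\lambda r^{-{\rm o}(1)}$. The first claim follows from Lemma \ref{frames}(\ref{frames2}) with $q$ large, Markov's inequality and the Borel--Cantelli lemma. For large $j$, the position and velocity at time $t_0$ of each minimizer considered lie within $Cr^2$ of the starting point of a frame of $\mathcal N_j$. In that frame, $|\xi(0)|+|\dot\xi(0)|\leq Cr\leq C\lambda$. We conclude by Lemma \ref{reg}(\ref{reg2}), since $1/(2-a)>2/3$.
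\end{proof}

\begin{lem}\label{oneside}
With probability one, for every $h'\in(0,\hh)$, there is $\Gamma<\infty$ such that
\begin{equation}\label{semi}
S(x+z)\leq S(x)+v\cdot z+\Gamma|z|^{1+h'}\qquad(x,z\in\R^d,\ v\in U(x)).
\end{equation}
\end{lem}

\begin{proof}
Choose a rational $\delta$ with $\hh-2\delta/3>h'$. By periodicity, we may assume that $x\in[0,1]^d$. Let $\gamma$ be a minimizer ending at $x$ with $\dot\gamma(t)=v$, and let $\xi$ represent it as in Lemma \ref{follow}. For $|z|\leq r$, use the competitor $\xi(s)+sz/r$ in \eqref{framemin}. By \eqref{noise}, we get $g(\xi(1)+z/r)\leq g(\xi(1))+C$. As $|v-V(t)|\leq Cr/\tau$, this means that
\[
S(x+z)-S(x)-v\cdot z\leq Cr^2/\tau\leq Cr^{1+h'}.
\]
Choosing $j$ with $r/2<|z|\leq r$ proves \eqref{semi} for all small $z$, uniformly in $x$ and $v$. The other values of $z$ only affect $\Gamma$, because $S$ and $U$ are bounded.
\end{proof}

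It follows that $S$ is Lipschitz and that $U(x)=\{\nabla S(x)\}$ wherever $S$ is differentiable. Adding two instances of \eqref{semi} gives the one-sided bound
\begin{equation}\label{oleinik}
(v'-v)\cdot(x'-x)\leq2\Gamma|x'-x|^{1+h'}\qquad(v\in U(x),\ v'\in U(x')).
\end{equation}
For the open ball $B(x,\rho)$, let
\[
\osc(x,\rho)=\diam\bigcup_{x'\in B(x,\rho)}U(x'),\qquad
\Delta(x,\rho)=\inf_{P\text{ affine}}\ \sup_{B(x,\rho)}|S-P|.
\]
Let also $D(x,\rho)$ be $S(x)$ minus the mean of $S$ on the cube $x+[-2\rho,2\rho]^d$.

\begin{lem}\label{osclem}
Suppose that \eqref{semi} holds. Then, for all $x$,
\begin{equation}\label{expo}
\min(1,h_u(x))=\min\Bigl(1,\liminf_{\rho\to0}\frac{\log\osc(x,\rho)}{\log\rho}\Bigr).
\end{equation}
Moreover, $\Delta(x,\rho)\leq\rho\osc(x,\rho)$, $|D(x,\rho)|\leq2\Delta(x,3\sqrt d\rho)$ and
\begin{equation}\label{oscD}
\osc(x,\rho)\leq C|D(x,\rho)|/\rho+C\Gamma\rho^{h'}.
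\end{equation}
\end{lem}

\begin{proof}
Let $H$ be a compact convex set that contains $\nabla S$ almost everywhere on $B(x,\rho)$. For $x'$ in this ball and $z$ small, $S(x'+z)-S(x')\geq\min_{p\in H}p\cdot z$. By \eqref{semi}, $U(x')\subseteq H$. Thus $\osc(x,\rho)$ is the diameter of $u(B(x,\rho))$, however $u$ is chosen at the shocks. This gives \eqref{expo} and the bound on $\Delta$. The bound on $D$ holds because $D$ vanishes for affine functions.

Now let $v\in U(x)$ and $v'\in U(x')$ with $|x'-x|<\rho$, and put $P(z)=S(x)+v\cdot(z-x)$. For $z$ in the cube, \eqref{semi} gives $S(z)\leq P(z)+C\Gamma\rho^{1+h'}$. Applied from $x$ to $x'$ and then from $x'$ to $z$, it also gives $S(z)\leq P(z)+(v'-v)\cdot(z-x')+C\Gamma\rho^{1+h'}$. Hence
\[
S(z)-P(z)\leq C\Gamma\rho^{1+h'}-\bigl((v-v')\cdot(z-x')\bigr)_+.
\]
The cube contains $B(x',\rho)$, so averaging yields $-D(x,\rho)\leq C\Gamma\rho^{1+h'}-c\rho|v-v'|$. This proves \eqref{oscD}.
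\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}

We begin with the upper bound.

\begin{prp}\label{upper}
With probability one, $\dim\widetilde E_h\leq d-1+h/\hh$ for all $h\in[0,\hh)$.
\end{prp}

\begin{proof}
Let $h'<\hh$ and $p>1/h'$, and choose $u$ periodic. Fix a coordinate vector $e_i$ and a point $x$, and consider the one-periodic function $w(s)=e_i\cdot u(x+se_i)$. By \eqref{semi}, it is almost everywhere the derivative of $s\mapsto S(x+se_i)$. By \eqref{oleinik},
\[
w(s')-w(s)\leq2\Gamma(s'-s)^{h'}\qquad(s<s').
\]
Consider nonoverlapping arcs of the circle, and let $\eta>0$. An arc on which $w$ increases by at least $\eta$ has length at least $(\eta/2\Gamma)^{1/h'}$, so there are at most $(2\Gamma/\eta)^{1/h'}$ of them. Suppose that $w$ decreases by at least $\eta$ on $n$ of the arcs. This loss is made up on the $n$ gaps between them, so $n\eta\leq2\Gamma n^{1-h'}$ by concavity. Again, $n\leq(2\Gamma/\eta)^{1/h'}$. As $ph'>1$, the sum of the $p$-th powers of the absolute increments of $w$ on the arcs is at most $C\Gamma^p$.

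Let $A_i$ be the operator of averaging over the segment $[-2\rho,2\rho]e_i$. Then $|(S-A_iS)(x+se_i)|$ is at most $C\rho$ times the oscillation of $w$ on $[s-2\rho,s+2\rho]$. We sum the $p$-th powers over an arithmetic progression of step $4\rho$, integrate over its starting point, and then integrate over the lines. For small $\rho$, this gives
\[
\|S-A_iS\|_{L^p(\T^d)}^p\leq C\Gamma^p\rho^{p+1}.
\]
The operators $A_i$ are contractions of $L^p$, and $D(\cdot,\rho)=\sum_iA_1\cdots A_{i-1}(S-A_iS)$. So $D(\cdot,\rho)$ obeys the same bound, and \eqref{oscD} yields
\begin{equation}\label{Lp}
\int_{\T^d}\osc(x,\rho)^p\,\dd x\leq C\Gamma^p\rho.
\end{equation}

Let $h_1>h$. By \eqref{expo}, each $x\in\widetilde E_h$ satisfies $\osc(x,2^{-j})\geq2^{-jh_1}$ for infinitely many $j$. For such $j$, we have $\osc(\cdot,(1+\sqrt d)2^{-j})\geq2^{-jh_1}$ on the whole dyadic cube of side $2^{-j}$ that contains $x$. By \eqref{Lp}, the torus has at most $C\Gamma^p2^{j(d-1+ph_1)}$ cubes with this property. Hence $\dim\widetilde E_h\leq d-1+ph_1$. We let $h_1\to h$ and $p\to1/\hh$.
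\end{proof}

The lower bound rests on the next lemma. Let $\mathcal J$ and $\omega$ be given by Lemma \ref{peaks}, and let $e=\omega/|\omega|$. For $y\in\R^d$, we write $y=y_1e+y_\perp$ with $y_\perp\perp e$, and we let
\[
\mathcal C=\{y \:|\: |y_1|\leq6,\ |y_\perp|\leq1\}.
\]
Let $\kappa_0>0$ be a small constant, chosen in the proof below. For $j\in\mathcal J$, we now take $r=r_j=2^{-j}$ and define $\tau=\tau_j$ by $\varsigma_j\tau^{3/2}/r^2=\kappa_0$. By Lemma \ref{peaks},
\begin{equation}\label{strength}
\tau_j\to0\qquad\text{and}\qquad r_j/\tau_j=r_j^{\hh+{\rm o}(1)}.
\end{equation}
Let $Z_j$ be the set of points $x$ such that the segment $x+[-12r,12r]e$ contains a shock of strength at least $r/(4\tau)$. This set is closed, because $U$ has a closed graph.

\begin{lem}\label{shock}
There are constants $\kappa_0,p_0,C_0>0$ with the following property. For every large $j\in\mathcal J$ and every $w\in\R^d$, there are a frame $(X,V)$ and an event $\mathcal E_{j,w}\in\trib_t$ such that $\prob(\mathcal E_{j,w}\,|\,\trib_{t_0})\geq p_0$ and such that, on this event,
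\begin{enumerate}
\item\label{shock1} the cylinder $X(t)+r\mathcal C$ is contained in $Z_j$;
\item\label{shock2} every minimizer $\gamma$ ending in this cylinder satisfies
\[
|\gamma(t_0)+2\tau\dot\gamma(t_0)-w|\leq C_0r.
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: the frame.} Let $y_0$ be the lexicographically first point that minimizes $y\mapsto S(y,t_0)+|w-y|^2/(4\tau)$, and let $v_0=(w-y_0)/(2\tau)$. In the frame started at $(y_0,v_0)$, this minimality reads
\begin{equation}\label{parabola}
f(0)=0\qquad\text{and}\qquad f(y)\geq-|y|^2/4\quad\text{for all }y.
\end{equation}
We shall use no other information about the past.

\emph{Step 2: the event.} We ask the force to raise a high ridge along $\{y_1=0\}$ during the time interval $[1/4,1/2]$. Let $\Lambda=200\cdot176^2$ and $\epsilon=1/(10\Lambda)$. Let $\mathcal P$ be the set of $k\in\mathcal K_j$ with $|rk-\omega|<\epsilon$, and let $\Sigma=\sum_{k\in\mathcal P}\sigma_k^2$. By Lemma \ref{peaks}, $\Sigma\geq c\varsigma_j^2$ for all large $j\in\mathcal J$. The function
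\[
\varphi(y)=\frac1\Sigma\sum_{k\in\mathcal P}\sigma_k^2\bigl(1+\cos(2\pi rk\cdot y)\bigr)
\]
is nonnegative and satisfies
\begin{equation}\label{ridge}
|\varphi(y)-1-\cos(2\pi|\omega|y_1)|\leq2\pi\epsilon|y|.
\end{equation}
Let $\psi(s)=\Leb([0,s]\cap[1/4,1/2])$ and $G_0(y,s)=G(y,s)-\Lambda(\varphi(y)-2)\psi(s)$. We define
\[
\mathcal E_{j,w}=\{\nrm{G_0}\leq\eps_0\}.
\]
Here $\eps_0\leq1$ is fixed so that $C_1\eps_0\leq10^{-3}$ and $C_{44}\eps_0^{1/2}\leq1/8$, where $C_{44}$ is the constant of Lemma \ref{reg}(\ref{reg2}) for $b=44$.

By Lemma \ref{frames}(\ref{frames2}), we can choose $\kappa_0$ so that $\prob(\nrm G\leq\eps_0)\geq1/2$. In Lemma \ref{frames}(\ref{frames1}), one passes from $G$ to $G_0$ by subtracting $\Lambda r^2\tau^{-3/2}\Sigma^{-1}\sigma_k\psi$ from $W_k$, for each $k\in\mathcal P$. The squared Cameron--Martin norm of this shift is
\[
\frac{\Lambda^2r^4}{4\tau^3\Sigma}\leq\frac{\Lambda^2}{4c\kappa_0^2}.
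\]
The event $\{\nrm G\leq\eps_0\}$ is symmetric and the Brownian motions are independent of $\trib_{t_0}$. The Cameron--Martin formula therefore gives
\[
\prob(\mathcal E_{j,w}\,|\,\trib_{t_0})\geq p_0=\tfrac12\exp\bigl(-\Lambda^2/(8c\kappa_0^2)\bigr).
\]

\emph{Step 3: bounds on the minimizers.} Assume from now on that $\mathcal E_{j,w}$ occurs. Up to an additive constant, the quantity minimized in \eqref{framemin} is
\[
\mathcal Q(\xi)=f(\xi(0))+\frac12\|\dot\xi\|_2^2+\Lambda\int_{1/4}^{1/2}\varphi(\xi(s))\,\dd s+\int_0^1G_0(\xi,\dd s).
\]
Let $y\in\mathcal C$, so that $|y|^2\leq37$. Choose $q=q_1e$ with $\cos(2\pi|\omega|q_1)=-1$ and $|q_1-y_1/3|\leq1$. Consider the path that moves linearly from $0$ to $q$ during $[0,1/4]$, stays at $q$ until time $1/2$, and then moves linearly to $y$. Its kinetic term is
\[
2q_1^2+|y-q|^2=\tfrac23y_1^2+3(q_1-y_1/3)^2+|y_\perp|^2\leq28.
\]
Each of its last two terms is at most $1$, by \eqref{ridge} and \eqref{noise}. So every optimal path $\xi$ ending at $y$ satisfies $\mathcal Q(\xi)\leq30$.

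On the other hand, $|\xi(0)|^2\leq3|y|^2+\frac32\|\dot\xi\|_2^2$. With \eqref{parabola} and \eqref{noise}, this gives
\[
\bigl(\tfrac18-10^{-3}\bigr)\|\dot\xi\|_2^2+\Lambda\int_{1/4}^{1/2}\varphi(\xi(s))\,\dd s\leq58.
\]
In particular,
\begin{equation}\label{bounds}
\|\dot\xi\|_2\leq22,\qquad\sup|\xi|\leq30,\qquad\Bigl|\int_0^1G_0(\xi,\dd s)\Bigr|\leq1.
\end{equation}
The ridge is absent during $[0,1/4]$ and $[1/2,1]$, and the mean of $\dot\xi$ on either interval has norm at most $44$. Lemma \ref{reg}(\ref{reg2}) applies there with $G_0$ and shows that
\begin{equation}\label{ends}
|\dot\xi(0)|\leq45\qquad\text{and}\qquad\bigl|\dot\xi(1)-2(y-\xi(1/2))\bigr|\leq1/8.
\end{equation}
Since $\gamma(t_0)+2\tau\dot\gamma(t_0)-w=r(\xi(0)+2\dot\xi(0))$, assertion (\ref{shock2}) holds with $C_0=120$.

\emph{Step 4: the shock.} We claim first that $|\xi_1(1/2)|>1/8$ for every optimal path ending in $\mathcal C$. Otherwise, by \eqref{bounds}, $|\xi_1|\leq1/4$ during a time $176^{-2}$ before $1/2$. There, $\varphi(\xi)\geq1/2$ by \eqref{ridge}. The ridge term would be at least $100$, whereas it is at most $58$.

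We claim next that $\xi_1(1/2)>0$ if $y_1=6$. Write $z=\xi(1/2)$ and suppose that $z_1\leq0$. By \eqref{parabola} and \eqref{bounds},
\[
\mathcal Q(\xi)\geq-\frac{|\xi(0)|^2}4+|z-\xi(0)|^2+|y-z|^2-1\geq-\frac{|z|^2}3+|y-z|^2-1.
\]
In the last expression, the component along $e$ contributes at least $36$, and the orthogonal component contributes at least $-|y_\perp|^2/2$. This contradicts $\mathcal Q(\xi)\leq30$. Likewise, $\xi_1(1/2)<0$ if $y_1=-6$.

Now fix $y_\perp$ with $|y_\perp|\leq1$. Consider the set of $y_1\in[-6,6]$ that are reached by an optimal path with $\xi_1(1/2)\geq1/8$, and the analogous set with $\xi_1(1/2)\leq-1/8$. Both are closed, by compactness. By the two claims, they are nonempty and cover $[-6,6]$. Hence they meet. At a common point, \eqref{ends} provides two optimal paths whose terminal velocities differ by at least $1/4$. In the original variables, this point is a shock of strength at least $r/(4\tau)$. There is one on each segment of the cylinder parallel to $e$, which proves (\ref{shock1}).
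\end{proof}

\begin{lem}\label{cover}
With probability one, Lebesgue-almost every point belongs to $Z_j$ for infinitely many $j\in\mathcal J$.
\end{lem}

\begin{proof}
Fix a ball $B$ with rational center and radius. Let $Y_j$ be the proportion of the points $w\in B\cap3C_0r_j\Z^d$ for which $\mathcal E_{j,w}$ occurs. For $n$ large, let $Y_n^*=\sup\{Y_j\,|\,j\in\mathcal J,\ j\geq n\}$. Lemma \ref{shock} gives $\esp[Y_n^*\,|\,\trib_{t-\tau_j}]\geq p_0$ for all $j\geq n$ in $\mathcal J$. The variable $Y_n^*$ is $\trib_t$-measurable, and $\trib_t$ is generated by the $\trib_s$ with $s<t$. Letting $j\to\infty$, we get $Y_n^*\geq p_0$ by martingale convergence. Thus $\limsup_jY_j\geq p_0$ almost surely.

For a given $j$, the cylinders attached to the events that occur are pairwise disjoint. Indeed, if two of them had a common point, Lemma \ref{shock}(\ref{shock2}) applied to a minimizer ending there would give $|w-w'|\leq2C_0r_j$. The same assertion shows that each cylinder lies within $3\tau_jv_{\max}+C_0r_j$ of its point $w$. For large $j$, they are therefore contained in the doubled ball $2B$, and
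\[
\Leb(Z_j\cap2B)\geq cY_j\Leb(B),
\]
where $c$ does not depend on $B$. By Fatou's lemma, $\Leb(2B\cap\limsup_jZ_j)\geq cp_0\Leb(B)$. Almost surely, this holds for all rational balls. So the complement of $\limsup_jZ_j$ has no density point, and it is null.
\end{proof}

We use the following transference result on the real line. Let $\rho_n\to0$, suppose that $\limsup_nB(x_n,\rho_n)$ has full Lebesgue measure, and let $0<s<1$. Then $\limsup_nB(x_n,\rho_n^{1/s})$ has infinite $\hau^s$-measure in every interval \cite[Theorem~2]{BV} and belongs to $\mathcal G^s(\R)$ \cite[Theorem~2]{Du}. We also use the slicing inequality
\begin{equation}\label{slice}
\int^*_{e^\perp}\hau^s\bigl(E\cap(z+\R e)\bigr)\,\dd z\leq C\hau^{d-1+s}(E)\qquad(0\leq s\leq1),
\end{equation}
see \cite[Theorem~7.7]{Ma}. When $d=1$, there is only one line and no slicing is needed.

\begin{proof}[End of the proof of Theorem \ref{main}]
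Assume that the conclusions of Lemma \ref{oneside}, Proposition \ref{upper} and Lemma \ref{cover} hold. By \eqref{expo} and \eqref{strength}, the set $\limsup_jZ_j$ is contained in $\widetilde E_{\hh}$. The sets $\widetilde E_h$ with $h<\hh$ are null by Proposition \ref{upper}. So $E_{\hh}$ has full measure.

By Fubini's theorem, almost every line $\mathcal L$ parallel to $e$ meets $\limsup_jZ_j$ in a set of full linear measure. Fix such a line. For each $j\in\mathcal J$, take a maximal $r_j$-separated subset $\mathcal X_j$ of the shocks in $\mathcal L\cap B(0,j)$ that have strength at least $r_j/(4\tau_j)$. The sets $\mathcal X_j$ are finite. Almost every point of $\mathcal L$ lies in infinitely many of the intervals with center $x'\in\mathcal X_j$ and radius $14r_j$.

Let $0<h<\hh$ and $s=h/\hh$, and put $\rho_j=(14r_j)^{1/s}$. Let $L_h$ be the set of points of $\mathcal L$ at distance less than $\rho_j$ from $\mathcal X_j$ for infinitely many $j$. At such a point $x$, and along these $j$,
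\[
\osc(x,\rho_j)\geq r_j/(4\tau_j)=\rho_j^{h+{\rm o}(1)}.
\]
Hence $L_h\subseteq\widetilde E_h$. By transference, $L_h$ has infinite $\hau^s$-measure in every interval of $\mathcal L$. Thus \eqref{slice} gives $\hau^{d-1+s}(\widetilde E_h\cap O)=\infty$ for every nonempty open set $O$. The set $\widetilde E_h\setminus E_h$ is a countable union of sets $\widetilde E_{h_1}$ with $h_1<h$. It is therefore $\hau^{d-1+s}$-null, by Proposition \ref{upper}, and $\hau^{d-1+s}(E_h\cap O)=\infty$.

For $h=0$, the shocks belong to $E_0$ and are dense in $\mathcal L$, so \eqref{slice} gives $\hau^{d-1}(E_0\cap O)=\infty$. Together with Proposition \ref{upper}, these bounds prove the theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
We keep the notation above. By \eqref{expo},
\[
\widetilde E_h=\bigcap_{n\geq1}\ \bigcup_{0<\rho<1/n}\{x \:|\: \osc(x,\rho)>\rho^{h+1/n}\}.
\]
This is a $G_\delta$-set, since $\osc(\cdot,\rho)$ is lower semicontinuous. Falconer's classes are invariant under rotations, so we may use dyadic cubes having an edge parallel to $e$. Let dyadic cubes $Q_i\subseteq Q$ cover $\widetilde E_h\cap Q$, and let $0<s'<s$. On almost every line $\mathcal L$ that meets $Q$, their traces cover $L_h\cap Q$, and $L_h\in\mathcal G^s(\R)$. By \eqref{net} in dimension one, the sum of $\ell(Q_i)^{s'}$ over the cubes that meet $\mathcal L$ is at least $\ell(Q)^{s'}$. Integrating over the lines gives
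\[
\sum\nolimits_i\ell(Q_i)^{d-1+s'}\geq\ell(Q)^{d-1+s'}.
\]
As $\ell(Q_i)\leq\ell(Q)$, this inequality persists for all smaller positive exponents. So \eqref{net} holds for every exponent less than $d-1+s$.
\end{proof}

\section{Proof of Theorem \ref{everywhere}}\label{proof2}

We prove that the potential is nowhere close to an affine function.

\begin{prp}\label{flat}
Suppose that the force is diffuse, and let $\delta\in(0,1)$. With probability one, for all large $j\in\mathcal J$ and all $x$,
\[
\Delta(x,3\sqrt d\,2^{-j})>2^{-j(1+\hh+7\delta/12)}.
\]
\end{prp}

\begin{proof}
We return to the parameters \eqref{param}, with which the right-hand side is $(r^2/\tau)\lambda^{5/4}$. Fix an integer $M>48d/\delta$, and let $N=4(M+1)$. For a function $\phi$ on $\R^d$, let $T\phi\in\R^M$ be the vector of second differences
\[
(T\phi)_n=\phi\bigl(\tfrac{n+1}Ne_1\bigr)-2\phi\bigl(\tfrac nNe_1\bigr)+\phi\bigl(\tfrac{n-1}Ne_1\bigr),\qquad1\leq n\leq M.
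\]

\emph{Step 1: flatness constrains the force.} Suppose that the inequality fails at some $x\in[0,1]^d$ for a large $j$. Apply Lemma \ref{osclem} with $h'>\hh-\delta/24$. Since $(r/\tau)\lambda^{5/8}=r^{\hh-\delta/24}$, we get
\[
\osc(x,r)\leq(r/\tau)\lambda^{5/8}.
\]
Take a minimizer ending at $x$, and a frame of $\mathcal N_j$ that follows it as in Lemma \ref{follow}. Then $|X(t)-x|<r/2$. For $|y|\leq1/2$, the point $X(t)+ry$ lies in $B(x,r)$, so every optimal path $\xi$ ending at $y$ has $|\dot\xi(1)|\leq C\lambda^{5/8}$. By Lemma \ref{reg}(\ref{reg2}), $\sup|\dot\xi|\leq\varrho$, where $\varrho=C_2\lambda^{5/8}$ for a deterministic constant $C_2$.

Let $f_\varrho(y)=\min_{|y'-y|\leq\varrho}f(y')$. We bound \eqref{framemin} from below with an optimal path, and from above with the straight path from a point $y'$ that realizes $f_\varrho(y)$. By \eqref{young},
\[
|g(y)-f_\varrho(y)-G(y,1)|\leq\varrho^2+C\nrm G\varrho^a\leq C\lambda^{5/4}\qquad(|y|\leq1/2).
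\]
Our assumption on $\Delta$ gives $|Tg|\leq C\lambda^{5/4}$. Hence, in some frame of $\mathcal N_j$,
\begin{equation}\label{cancel}
|TG(\cdot,1)+Tf_\varrho|\leq C_3\lambda^{5/4},
\end{equation}
where $C_3$ is deterministic.

\emph{Step 2: the constraint is unlikely.} In a given frame, $Tf_\varrho$ is $\trib_{t_0}$-measurable, while $TG(\cdot,1)$ is Gaussian and independent of $\trib_{t_0}$. Let $b$ be a unit vector of $\R^M$. By Lemma \ref{frames}(\ref{frames1}), the variance of $b\cdot TG(\cdot,1)$ is
\[
\lambda^2r^{-2\alpha}\sum_k\sigma_k^2|P(z_k)|^2,\qquad
P(z)=(z-1)^2\sum_{n=1}^Mb_nz^{n-1},\quad z_k={\rm e}^{2\pi{\rm i}r(k\cdot e_1)/N}.
\]
The polynomial $P$ has degree at most $M+1$, and its largest coefficient is bounded below in terms of $M$. Factorizing $P$ shows that $|P(z)|\geq c\,\eta^{M+1}$ whenever $|z|=1$ and $z$ is at distance at least $\eta\in(0,1)$ from all the roots.

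Take $\eta=\lambda^{1/(10(M+1))}$, so that $\eta\geq r$. At most $C\eta r^{-d}$ frequencies $k\in\mathcal K_j$ have $z_k$ within $\eta$ of a root. By \eqref{diffuse}, they contribute at most $\eta r^{2\alpha-{\rm o}(1)}$ to $\varsigma_j^2$. For large $j\in\mathcal J$, this is less than $\varsigma_j^2/2$, by Lemma \ref{peaks}. The variance is therefore at least
\[
c\lambda^2r^{-2\alpha}\varsigma_j^2\lambda^{1/5}\geq\lambda^{9/4},
\]
uniformly in $b$. So the density of $TG(\cdot,1)$ is bounded by $C\lambda^{-9M/8}$, and \eqref{cancel} has probability at most $C\lambda^{M/8}$.

The probability that \eqref{cancel} holds in some frame of $\mathcal N_j$ is thus at most $Cr^{\delta M/8-6d}$. This is summable over $j\in\mathcal J$, and the Borel--Cantelli lemma concludes the proof.
\end{proof}

We apply Proposition \ref{flat} to all rational $\delta\in(0,1)$. Since $\Delta(x,\rho)\leq\rho\osc(x,\rho)$ and $\hh<1$, formula \eqref{expo} shows that almost surely $h_u(x)\leq\hh$ for all $x$. Together with Theorem \ref{main}, this proves Theorem \ref{everywhere}.

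\section{Proof of Proposition \ref{cusp}}\label{proof3}

We have $|S(x')-S(x)-u(x)\cdot(x'-x)|\leq|x'-x|\osc(x,2|x'-x|)$. By \eqref{expo}, it follows that $h_S(x)\geq1+\min(1,h_u(x))$.

Conversely, suppose that $h_S(x)>1+h$ for some $h\in(0,1)$. Then $\Delta(x,\rho)={\rm O}(\rho^{1+h})$. Lemma \ref{osclem} gives $\osc(x,\rho)={\rm O}(\rho^{\min(h,h')})$ for every $h'<\hh$. Therefore,
\[
h_u(x)\geq\min(h_S(x)-1,\hh).
\]
If $h_u(x)<\hh$, the two inequalities yield $h_S(x)=1+h_u(x)$. If the force is diffuse, Proposition \ref{flat} shows that $h_S(x)\leq1+\hh$ everywhere. With Theorem \ref{everywhere}, the two inequalities then yield $h_S(x)=1+h_u(x)$ at every point.

\end{document}
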